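\documentclass[reqno,11pt]{amsart}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\vs}{\vspace{3mm}}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Rational probabilistic zeta functions]{On the rationality of probabilistic \\ zeta functions of profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the probabilistic zeta function of a finitely generated profinite group is rational if and only if the group has finitely many maximal subgroups. This was conjectured by Detomi and Lucchini in 2006, and it was previously known under restrictions on the composition factors. The proof passes to the overgroups of a Sylow $2$-subgroup and reduces to almost simple groups. We also obtain the analogous theorem for subgroups of odd index, and we show that the zeta function detects whether the order of the group has finitely many prime divisors.
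\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Let $G$ be a finitely generated profinite group and let $\mu$ be the M\"obius function of its lattice of open subgroups, so $\mu(G,G)=1$ and $\sum_{K\geqs H}\mu(K,G)=0$ for $H<G$. There are finitely many open subgroups of each index, so we can form the formal Dirichlet series
\[
P_G(s)=\sum_{n\geqs 1}\frac{a_n(G)}{n^s},\qquad a_n(G)=\sum_{|G:H|=n}\mu(H,G).
\]
Its inverse is the \emph{probabilistic zeta function} of $G$, introduced by Mann \cite{Mann} and, for finite groups, by Boston \cite{Bos}. The name comes from a formula of Hall \cite{Hall}: if $G$ is finite, then $P_G(k)$ is the probability that $k$ random elements generate $G$. A Dirichlet series is \emph{rational} if it is a quotient of two finite Dirichlet series with integer coefficients. Our aim is to determine the groups $G$ for which $P_G(s)$ is rational.

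If $\mu(H,G)\neq 0$, then $H$ is an intersection of maximal subgroups. So $P_G(s)$ is a finite series when $G$ has finitely many maximal subgroups, that is, when the Frattini subgroup $\Phi(G)$ is open. In \cite{DL06}, Detomi and Lucchini conjectured that there are no other groups with a rational series, and they proved this for prosoluble groups. The difficulty is that $\mu$ takes both signs, so the contributions of infinitely many subgroups could conceivably cancel or telescope.

The conjecture has since been established in several further cases. Detomi and Lucchini \cite{DL07} treat the groups in which almost all composition factors are cyclic or alternating. Duong and Lucchini treat the groups in which almost all nonabelian composition factors are of Lie type in one fixed characteristic, or are sporadic \cite{DuL2}, or are of the form ${\rm L}_2(p)$ with $p$ prime \cite{DuL1}. Another restricted class is handled by Duong \cite{Du}. As far as we know, the general problem has remained open even when $P_G(s)$ is assumed to be a finite series. Our first result proves the conjecture in full.

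\begin{theorem}\label{t:main}
Let $G$ be a finitely generated profinite group. Then $P_G(s)$ is rational if and only if $G/\Phi(G)$ is finite.
\end{theorem}

We will deduce this from a statement about Sylow subgroups. Let $R$ be a Sylow $2$-subgroup of $G$, let $\mathcal{M}(R)$ be the set of maximal open subgroups containing $R$, and put
\[
P_G^{\odd}(s)=\sum_{n\text{ odd}}\frac{a_n(G)}{n^s}.
\]

\begin{theorem}\label{t:odd}
Let $G$ be a finitely generated profinite group with a Sylow $2$-subgroup $R$. Then the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $P_G^{\odd}(s)$ is rational.
\item[{\rm (ii)}] $G$ has finitely many maximal subgroups of odd index.
\item[{\rm (iii)}] $\mathcal{M}(R)$ is finite.
\end{itemize}
If these conditions hold, then $G$ has a prosoluble open normal subgroup.
\end{theorem}

One cannot argue with one prime at a time here. For example, if $G$ is the profinite completion of $C_p\wr\mathbb{Z}$, then $G$ has infinitely many maximal subgroups of $p$-power index, but the terms of $P_G(s)$ indexed by powers of $p$ sum to $(1-p^{-s})(1-p^{2-s})/(1-p^{1-s})$. In this example, the set $\pi(G)$ of primes dividing the orders of the finite continuous quotients of $G$ is infinite. The main step in our proof shows that the odd coefficients always detect this.

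\begin{theorem}\label{t:primes}
Let $G$ be a finitely generated profinite group. Then $\pi(G)$ is finite if and only if there are finitely many primes that divide an odd integer $n$ with $a_n(G)\neq 0$.
\end{theorem}

We record two consequences. For a finitely generated abstract group $\Gamma$, the series $P_\Gamma(s)$ is defined in the same way, using the subgroups of finite index.

\begin{corol}\label{c:main}
\mbox{}
\begin{itemize}
\item[{\rm (i)}] If a finitely generated profinite group $G$ is not virtually prosoluble, then $a_n(G)\neq 0$ for infinitely many odd $n$.
\item[{\rm (ii)}] If $\Gamma$ is a finitely generated group, then $P_\Gamma(s)$ is rational if and only if $\Gamma$ has finitely many maximal subgroups of finite index.
\end{itemize}
\end{corol}

Our approach is modelled on the work of Baumeister, Burness, Guralnick and Tong-Viet \cite{BBGT} on the maximal overgroups of a Sylow subgroup. There, the Frattini argument provides a core-free overgroup, the overgroups are transferred from a minimal normal subgroup to one of its simple factors, and primitive prime divisors restrict the possibilities in the resulting almost simple group. We follow the same three steps for the prime $2$, recording the overgroups in an almost simple group $X$ by a polynomial $F_X$ in several variables. The groups with a unique maximal overgroup, studied in \cite{Asch,BBGT}, appear as the last case in the proof of Theorem \ref{t:primes}.

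Several other ingredients come from earlier work. The factorisation of $P_G(s)$ along a chief series goes back to Gasch\"utz \cite{Gas}, and the formula for a nonabelian chief factor is due to Jim\'enez-Seral \cite{JS}. Discarding the indices divisible by a chosen prime is a device used in \cite{DuL1,DuL2}, and the comparison of power sums in Lemma \ref{l:power} is adapted from \cite{DL06}. What allows us to mix arbitrary composition factors is a dichotomy. If $F_X$ is a product of polynomials in single monomials, then these can be taken to be binomials with a common sign, and they cannot cancel one another (Proposition \ref{p:split}). Irreducible factors of any other kind cannot be cancelled by such binomials, even in an infinite product (Proposition \ref{p:sign}).

The paper is organised as follows. Section \ref{s:prel} collects the results we quote, including those that depend on the classification of finite simple groups. In Section \ref{s:red} we express $P_G^{\odd}(s)$ in terms of the polynomials $F_X$, and these are studied in Section \ref{s:as}. Section \ref{s:prod} concerns infinite products and involves no group theory. We prove Theorem \ref{t:primes} in Section \ref{s:primes} and the remaining results in Section \ref{s:main}.

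\vs

\noindent\textbf{Notation.} Maximal subgroups of profinite groups are assumed to be open. If $\sigma$ is a set of primes, then a \emph{$\sigma$-number} is a positive integer with all its prime divisors in $\sigma$, and a subgroup has \emph{$\sigma$-index} if its index is a $\sigma$-number. We write $v_\ell$ for the $\ell$-adic valuation, $\Omega(n)=\sum_\ell v_\ell(n)$, and $\Phi_e$ for the $e$-th cyclotomic polynomial.

\section{Preliminaries}\label{s:prel}

\subsection{Prime divisors}

We need the following classical results, which can be found in \cite{Zsig}, \cite{Sie}, \cite{Erd} and \cite{Nag}, respectively. (In (iv), the cases $n<30$ are checked directly.)

\begin{lem}\label{l:nt}
\mbox{}
\begin{itemize}
\item[{\rm (i)}] If $p$ is a prime and $d>6$, then there is a prime $\ell$ such that $p$ has order $d$ modulo $\ell$. Such a \emph{primitive prime divisor} of $p^d-1$ satisfies $\ell>d$.
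\item[{\rm (ii)}] If $g\in\mathbb{Z}[x]$ is nonzero and has at least two distinct complex roots, then the largest prime divisor of $g(n)$ tends to infinity with $n$.
\item[{\rm (iii)}] If $n\geqs 2k\geqs 2$, then $n(n-1)\cdots(n-k+1)$ has a prime divisor greater than $k$.
\item[{\rm (iv)}] If $n\geqs 9$, then there is a prime $\ell$ with $2n/3<\ell\leqs n$.
\end{itemize}
\end{lem}

\subsection{Dirichlet series}

Set $y_n=n^{1-s}$, so that $y_my_n=y_{mn}$. We write a Dirichlet series over $\mathbb{Q}$ as $f=\sum_n b_ny_n$ and view it as a power series in the independent variables $y_p$, with $p$ prime. These series form an integral domain. The \emph{support} of $f$ is $\{n : b_n\neq 0\}$, and $f$ \emph{involves} a prime $\ell$ if $\ell$ divides a member of the support. For a set of primes $\sigma$ and an integer $r\geqs 1$, there are ring homomorphisms given by
\[
f^\sigma=\sum_{n\text{ a }\sigma\text{-number}}b_ny_n,\qquad f^{[r]}=\sum_n b_ny_n^r=f(rs-r+1).
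\]
We write $f^{\odd}$ for $f^\sigma$ when $\sigma$ is the set of odd primes. A product of series with constant term $1$ \emph{converges} if each $n>1$ lies in the support of only finitely many factors. Logarithms are taken formally.

\begin{lem}\label{l:rat}
If $f$ is rational, then $f$ involves finitely many primes and $f^{\odd}$ is rational.
\end{lem}

\begin{proof}
Write $Bf=A$, where $A$ and $B\neq 0$ are polynomials, and let $\sigma$ be the set of primes they involve. Then $Bf^\sigma=A$, so $f=f^\sigma$. The largest power of $y_2$ dividing $B$ also divides $A$. After cancelling it, we have $B^{\odd}\neq 0$ and $B^{\odd}f^{\odd}=A^{\odd}$.
\end{proof}

Let $\PP$ be the set of polynomials in the $y_p$ with integer coefficients and constant term $1$. By Gauss's lemma, we may take the irreducible factors of a member of $\PP$ to lie in $\PP$. We call $f\in\PP$ \emph{monogenic} if it is a polynomial in a single monomial $y_m$, and \emph{split} if it is a product of monogenic polynomials. A factor of a polynomial in $y_m$ is homogeneous in every grading for which $y_m$ has degree zero. Hence the factors in $\PP$ of a monogenic polynomial are monogenic, and those of a split polynomial are split. We reserve the term \emph{binomial} for an expression
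\[
1-\alpha y_n\qquad(n>1,\ \alpha\in\mathbb{Q},\ \alpha>0).
\]
The logarithm of a binomial is nonzero and has no positive coefficient.

\subsection{Supplements}

Let $N$ be a normal subgroup of a finite group $L$. A \emph{supplement} is a subgroup $H$ with $HN=L$, in which case $|L:H|=|N:H\cap N|$. Put
\[
P_{L,N}(s)=\sum_{HN=L}\frac{\mu(H,L)}{|L:H|^s}.
\]
Then $P_L=P_{L/N}P_{L,N}$ (see \cite{Gas} and \cite[Section 2.2]{Bro}). We also recall from \cite{Hall} that
\begin{equation}\label{e:hall}
\mu(H,L)=\sum_{\mathcal{J}}(-1)^{|\mathcal{J}|},
\end{equation}
where $\mathcal{J}$ runs over the sets of maximal subgroups of $L$ with intersection $H$.

Let $\HH^\sigma$ be the set of proper supplements $H$ of $\sigma$-index with $\mu(H,L)\neq 0$. Each member of $\HH^\sigma$ is the intersection of its maximal overgroups. These lie in $\HH^\sigma$ and have M\"obius number $-1$. This gives the following observation.

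\begin{lem}\label{l:least}
If $\HH^\sigma$ has members of index $n$ and they are all maximal in $L$, then the coefficient of $y_n$ in $P_{L,N}$ is negative. This applies to the least index of a member of $\HH^\sigma$. In particular, $P_{L,N}^\sigma\neq 1$ if there is a proper supplement of $\sigma$-index.
\end{lem}

For an almost simple group $X$ with socle $T$, we define
\[
F_X=P_{X,T}^{\odd}.
\]

\begin{lem}\label{l:frat}
We have $F_X\in\PP$ and $F_X\neq 1$.
\end{lem}

\begin{proof}
The conjugates of a supplement $H$ of index $n$ contribute $\mu(H,X)y_n/|N_X(H):H|$ to $P_{X,T}$. By \cite[Theorem 4.5]{HIO}, $|N_X(H):H|$ divides $\mu(H,X)|X:HX'|$. Since $HX'=X$, it follows that $F_X\in\PP$. If $R_0$ is a Sylow $2$-subgroup of $T$, then the Frattini argument shows that $N_X(R_0)$ is a proper supplement of odd index (as in \cite[Lemma 2.3]{BBGT}). Now apply Lemma \ref{l:least}.
\end{proof}

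\subsection{Subgroup structure}

We will use the following coarse form of the classification of the primitive groups of odd degree, due to Liebeck and Saxl \cite{LS} and Kantor \cite{Kan} (see also \cite{Mas}).

\begin{thm}\label{t:ls}
Let $T$ be a simple group of Lie type over $\mathbb{F}_q$ and let $K$ be a maximal subgroup of odd index. Then either $K$ is parabolic, or $q$ is odd and one of the following holds, up to an isomorphism of the pair $(T,K)$:
\begin{itemize}
\item[{\rm (a)}] $K$ is the normaliser of a group of the same type as $T$ over a proper subfield.
\item[{\rm (b)}] $T$ is classical and $K$ is the stabiliser of a nondegenerate subspace of the natural module, or of a direct sum decomposition into subspaces of equal dimension (nondegenerate and pairwise orthogonal, unless $T$ is linear).
\item[{\rm (c)}] $T={\rm L}_2(q)$ and $K$ is dihedral of order $q\pm 1$.
\item[{\rm (d)}] $T$ is exceptional and $K$ is the normaliser of a reductive subgroup of maximal rank, or $(T,K)=({}^3D_4(q),G_2(q))$.
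\item[{\rm (e)}] The rank of $T$ and the order of $K$ are bounded by absolute constants.
\end{itemize}
\end{thm}

The next result is a special case of a theorem of Liebeck, Praeger and Saxl.

\begin{thm}\label{t:lps}
Let $T$ be a nonabelian finite simple group and let $K$ be a proper subgroup of odd index with $\pi(K)=\pi(T)$. Then either $T=A_n$ with $n\geqs 9$, or $(T,K)$ is in Table \ref{tab:ex}.
\end{thm}

\begin{table}[h]
\[
\begin{array}{lllrrr}\hline
T & |T| & K & |T:K| & \ell & m\\ \hline
{\rm L}_6(2) & 2^{15}\cdot 3^4\cdot 5\cdot 7^2\cdot 31 & 2^5{:}{\rm L}_5(2) & 63 & 31 & 651\\
{\rm U}_4(2) & 2^6\cdot 3^4\cdot 5 & 2^4{:}A_5 & 27 & 5 & 45\\
\Omega_8^+(2) & 2^{12}\cdot 3^5\cdot 5^2\cdot 7 & 2^6{:}A_8 & 135 & 7 & 1575\\
{\rm McL} & 2^7\cdot 3^6\cdot 5^3\cdot 7\cdot 11 & {\rm M}_{22} & 2025 & 11 & 275\\ \hline
\end{array}
\]
\caption{The pairs $(T,K)$ in Theorem \ref{t:lps}; the last two columns are used in Proposition \ref{p:split}}
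\label{tab:ex}
\end{table}

\begin{proof}
The pairs with $\pi(K)=\pi(T)$ are determined in \cite[Corollary 5]{LPS}, and those with $K$ maximal are also listed in \cite[Theorem 2.2]{BC}. In the infinite families of Lie type, the index has the form $q^d(q^d-1)/2$ or $q^{d-1}(q^d-1)/(2,q-1)$ with $d$ even, so it is even. For $T=A_n$ with $n\leqs 8$, the index is $6$ or $8$. The remaining maximal subgroups of odd index are those in Table \ref{tab:ex}. Finally, suppose $K<M$ with $(T,M)$ in the table. Then $O_2(M)\leqs K$, and we obtain an example in the simple group $M/O_2(M)\in\{{\rm L}_5(2),A_5,A_8,{\rm M}_{22}\}$. But we have just seen that these groups have no maximal examples.
\end{proof}

\section{The reduction theorem}\label{s:red}

The following formula is a case of the results of Jim\'enez-Seral \cite{JS}. We include a proof, based on the correspondence between maximal overgroups in \cite[Lemmas 3.2 and 3.4]{BBGT}.

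\begin{lem}\label{l:wreath}
Let $L$ be a finite group with a nonabelian minimal normal subgroup $N=T_1\times\cdots\times T_r$, where the $T_j$ are simple. Set $T=T_1$ and $X=N_L(T)/C_L(T)$. Then $P_{L,N}^{\odd}=F_X^{[r]}$.
\end{lem}

\begin{proof}
For a supplement $K$ of $N$, let $\chi_L(K)$ be the sum of $\mu(H,L)$ over the subgroups $H\geqs K$ of odd index. Let $Y$ be the image of $N_K(T)$ in $X$, which is a supplement of $T$. We claim that $\chi_L(K)=\chi_X(Y)$.

Let $\mathcal{U}$ be the set of maximal proper $Y$-invariant subgroups of $T$ that have odd index. For $U\in\mathcal{U}$, let $\widehat{U}\cong U^r$ be the product of the $K$-conjugates of $U$. Since $N_T(U)$ is proper and $Y$-invariant, it equals $U$. So $\widehat{U}$ is self-normalising in $N$ and therefore contains $K\cap N$. Thus $K\widehat{U}\cap N=\widehat{U}$.

Suppose $W<N$ is $K$-invariant of odd index. Then $W\cap T\neq 1$, and the projection of $W$ to $T$ normalises $W\cap T$. This projection is proper, since otherwise $T\leqs W$ and $W=N$. It is also $Y$-invariant of odd index, so $W\leqs\widehat{U}$ for some $U\in\mathcal{U}$. Every overgroup $H$ of $K$ equals $K(H\cap N)$, so the maximal overgroups of $K$ of odd index are precisely the groups $K\widehat{U}$ with $U\in\mathcal{U}$. For $\mathcal{J}\subseteq\mathcal{U}$, the corresponding intersection has index $|T:\bigcap\mathcal{J}|^r$. By \eqref{e:hall}, $\chi_L(K)$ is the sum of $(-1)^{|\mathcal{J}|}$ over the subsets $\mathcal{J}$ for which $|T:\bigcap\mathcal{J}|$ is odd. The same calculation applies to $(X,T,Y)$, and the claim follows.

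Now fix generators $g_1,\ldots,g_k$ of $L$. Choose $x_a\in g_aN$ uniformly and independently, and put $K=\langle x_1,\ldots,x_k\rangle$. A supplement $H$ contains $K$ with probability $|L:H|^{-k}$, so the expected value of $\chi_L(K)$ is $P_{L,N}^{\odd}(k)$.

Consider the connected graph with vertices $T_1,\ldots,T_r$ and the $rk$ edges $T_j\to T_j^{g_a}$. Conjugation by $x_a$ attaches an isomorphism to each edge. This is a fixed isomorphism followed by a uniformly random inner automorphism, and these $rk$ inner automorphisms are independent. Fix a spanning tree and condition on the isomorphisms attached to its edges. By Schreier's lemma, $Y$ is generated by the $rk-r+1$ automorphisms of $T$ obtained from the fundamental cycles. Each cycle uses its own edge outside the tree exactly once. Hence these automorphisms are independent and uniformly distributed in fixed cosets of $T$, and the cosets generate $X/T$. So the expected value of $\chi_X(Y)$ is $F_X(rk-r+1)$. The two finite Dirichlet series in the statement therefore agree at all large integers $k$, and so they are equal.
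\end{proof}

Our main results are trivial for finite groups, so from now on $G$ is an infinite finitely generated profinite group. Fix a chain $G=G_0>G_1>\cdots$ of open normal subgroups with trivial intersection, such that $N_i=G_i/G_{i+1}$ is a minimal normal subgroup of $L_i=G/G_{i+1}$. Write $N_i\cong T_i^{r_i}$ with $T_i$ simple (possibly abelian), and set
\[
P_i=P_{L_i,N_i},\qquad Q_i=P_i^{\odd}.
\]
If $T_i$ is nonabelian, let $X_i$ be the almost simple group induced on a simple factor of $N_i$ by its normaliser in $L_i$, and put $F_i=F_{X_i}$.

\begin{thm}\label{t:red}
We have convergent products $P_G=\prod_iP_i$ and $P_G^{\odd}=\prod_iQ_i$, and the following hold:
\begin{itemize}
\item[{\rm (i)}] If $T_i=C_p$, then $P_i=1-\alpha_iy_p^{r_i}$, where $\alpha_ip^{r_i}$ is the number of complements to $N_i$ in $L_i$.
\item[{\rm (ii)}] If $T_i$ is nonabelian, then $Q_i=F_i^{[r_i]}\neq 1$.
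\item[{\rm (iii)}] If $\sigma$ is a set of primes and $P_i^\sigma=1$ for all $i\geqs k$, then every maximal subgroup of $G$ of $\sigma$-index contains $G_k$.
\end{itemize}
\end{thm}

\begin{proof}
For each proper open subgroup $H$ there is a unique $i$ with $G_{i+1}\leqs H$ and $G_i\not\leqs H$. Since there are finitely many subgroups of each index, the products converge, and $P_G$ is the limit of $P_{G/G_k}=\prod_{i<k}P_i$. A proper supplement to an abelian minimal normal subgroup is a complement and is maximal, which gives (i). Part (ii) follows from Lemmas \ref{l:frat} and \ref{l:wreath}. If the above subgroup $H$ is maximal, then $H/G_{i+1}$ supplements $N_i$, so (iii) follows from Lemma \ref{l:least}.
\end{proof}

\section{Almost simple groups}\label{s:as}

In this section $X$ is an almost simple group with socle $T$. We prove two properties of $F_X$.

\begin{prop}\label{p:finite}
Let $\sigma$ be a finite set of odd primes. There is a constant $c(\sigma)$ with the following property. If $|T|>c(\sigma)$ and $K<T$ has $\sigma$-index, then $T=A_n$ and $K=A_{n-1}$ is a point stabiliser. In particular, if $|T|>c(\sigma)$ then either $F_X^\sigma=1$, or $T=A_n$ and $F_X^\sigma=1-y_n$.
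\end{prop}

\begin{proof}
The final assertion follows from the first, since the $n$ point stabilisers in $X$ contribute $-n\cdot n^{-s}=-y_n$. Below, the words ``large'' and ``bounded'' refer to bounds depending only on $\sigma$. We may ignore finitely many simple groups.

\vs

\noindent\emph{Case 1. $T=A_n$ with $n$ large.}

\vs

Choose a prime $\ell\notin\sigma$ with $n/2<\ell\leqs n-4$, so $K$ contains an $\ell$-cycle. If $d\in\{n-1,n\}$, then a transitive subgroup of $A_d$ containing an $\ell$-cycle is primitive, and it equals $A_d$ by Jordan's theorem \cite[Theorem 3.3E]{DM}. So it suffices to show that $K$ stabilises no subset of size $k$ with $2\leqs k\leqs n/2$.

If it does, then $\binom{n}{k}$ is a $\sigma$-number. Every prime power dividing $\binom{n}{k}$ is at most $n$, so $\binom{n}{k}\leqs n^{|\sigma|}$ and hence $k\leqs|\sigma|$. But $n(n-1)$ divides $k!\binom{n}{k}$, so its prime divisors are bounded. This contradicts Lemma \ref{l:nt}(ii).

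\vs

\noindent\emph{Case 2. $T$ is of Lie type over $\mathbb{F}_q$, where $q=p^f$.}

\vs

We must show that $|T|$ is bounded. We may assume $K$ is maximal, so Theorem \ref{t:ls} applies.

First suppose $T$ is classical of large dimension $d$. Then $K$ is parabolic or is as in (a) or (b). In each case, $K$ has a section that is an alternating group of degree at least $\sqrt{d}$, or a simple classical group of dimension at least $\sqrt{d}$. By Fermat's Little Theorem and the order formulae, a simple classical group of dimension at least $2\ell$ has order divisible by the odd prime $\ell$. So every prime in $\sigma$ divides $|K|$, and thus $\pi(K)=\pi(T)$. This contradicts Theorem \ref{t:lps}. Hence the rank of $T$ is bounded, and we can write
\[
|T|=\frac{1}{\delta}\,q^{N}\prod_{e=1}^{h}\Phi_e(q)^{m_e},
\]
where $m_h>0$ and $\delta$ and $h$ are bounded.

If $K$ is parabolic, then $\Phi_h(q)$ divides $|T:K|$. For $h\geqs 3$, Lemma \ref{l:nt}(ii) bounds $q$. Otherwise $T={\rm L}_2(q)$ and $|T:K|=q+1$, so $q$ is even and we apply the same lemma to $q(q+1)$.

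Now assume $K$ is not parabolic. Then $K$ does not contain a Sylow $p$-subgroup, so $p\in\sigma$ and it remains to bound $f$. Suppose $f$ is large and let $\ell_e$ be a primitive prime divisor of $p^{ef}-1$, for $1\leqs e\leqs h$. Since $\ell_e>f$, this prime is not in $\sigma$, and it divides $\Phi_e(q)$ but none of the other $\Phi_{e'}(q)$ with $e'\leqs h$. In case (a), $\ell_h$ divides $|T|$ but not $|K|$, which is a contradiction. In cases (b)--(e), the order formulae show that $|K|$ divides
\[
c\,q^{N}\prod_{e=1}^{h}\Phi_e(q)^{k_e},
\]
where $c$ is bounded and $k_e<m_e$ for some $e$. Indeed, up to a bounded factor, $|K|$ is the number of rational points of a proper connected reductive subgroup (possibly trivial) of the ambient algebraic group. The degree of the cyclotomic part of its order polynomial is given by the dimension of a Borel subgroup, so it is smaller than for $T$. For such an $e$, the prime $\ell_e$ divides $|T:K|$, which is again a contradiction.
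\end{proof}

\begin{prop}\label{p:split}
If $F_X$ is split, then it is a product of binomials.
\end{prop}

\begin{proof}
Write $F=F_X$ and let $\sigma$ be a finite set of odd primes. If $g$ is monogenic then $g^\sigma\in\{g,1\}$, so $F^\sigma$ is split. We start with the following observation.

\vs

\noindent $(\star)$ \emph{Let $\ell\in\sigma$ and suppose $m$ is the least multiple of $\ell$ in the support of $F^\sigma$, with coefficient $-\alpha$. If $v_\ell(m)$ is the maximum of $v_\ell$ on this support, then $F^\sigma=(1-\alpha y_m)F^{\sigma\setminus\{\ell\}}$.}

\vs

To see this, let $D$ be the product of the irreducible factors of $F^\sigma$ that involve $\ell$, so $F^\sigma=DF^{\sigma\setminus\{\ell\}}$. Write $D=\prod_jC_j(y_{m_j})$, where the $C_j$ are nonconstant with constant term $1$, and the $m_j$ are distinct multiples of $\ell$ that are not proper powers. Order monomials by their subscripts. The first nonconstant term of $D$ is $-\alpha y_m$. Distinct $m_j$ have no positive power in common, so this is the first nonconstant term of one of the factors $C_j(y_{m_j})$. The degree of $D$ in $y_\ell$ is $v_\ell(m)$, so this factor has no further terms and there are no further factors. This proves $(\star)$.

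We now show by induction on $|\sigma|$ that $F^\sigma$ is a (possibly empty) product of binomials. We may assume $\HH=\HH^\sigma$ is nonempty. By $(\star)$ and Lemma \ref{l:least}, it suffices to find a prime $\ell$ dividing the index of some member of $\HH$, such that the least such index $m$ has the following properties:
\begin{itemize}
\item[(I)] every member of $\HH$ of index $m$ is maximal in $X$;
\item[(II)] $v_\ell(|X:H|)\leqs v_\ell(m)$ for all $H\in\HH$.
\end{itemize}

\vs

\noindent\emph{Case 1. $T$ is not an alternating group of degree at least $9$.}

\vs

Let $H\in\HH$ have the least possible index $n$ and put $K=H\cap T$. Any prime in $\pi(T)\setminus\pi(K)$ satisfies (I) and (II), with $m=n$. So we may assume $(T,K)$ is in Table \ref{tab:ex}, and we will derive a contradiction.

Take $\ell$ and $m$ from the table, so $v_\ell(|T|)=1$ and $\ell\nmid n$. Here $m$ is the least odd multiple of $\ell$ that is the index of a subgroup of $T$, and all subgroups of index $m$ are maximal. (In the first three rows, the subgroups of odd index are the parabolic subgroups; for ${\rm McL}$, see \cite{Atlas}.) For $T={\rm L}_6(2)$ or ${\rm McL}$, the outer automorphisms do not fix the class of $K$, so $X=T$. In the other two cases, $T$ has a unique class of subgroups of index $m$. So $X$ always has a supplement of index $m$, and $m$ lies in the support of $F$ by Lemma \ref{l:least}. So does $n$.

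Applying $(\star)$ with the set of all odd primes in $\pi(T)$, we deduce that $mn$ lies in the support of $F$. Thus $T$ has a subgroup of index $mn$. In the last three rows, $mn$ does not divide $|T|$. For ${\rm L}_6(2)$, a Borel subgroup has index $615195=15mn$. But its index in a proper parabolic subgroup is a product of numbers from $\{3,21,315,9765\}$, so it is never $15$. This is the required contradiction.

\vs

\noindent\emph{Case 2. $T=A_n$ with $n\geqs 9$.}

\vs

Fix a prime $\ell_0$ with $2n/3<\ell_0\leqs n$, so $v_{\ell_0}(|X|)=1$. Each member of $\HH$ contains a double transposition and does not contain $A_n$, so it is not primitive (see \cite[Section 3.3]{DM}). A transitive imprimitive subgroup has order prime to $\ell_0$. Hence any maximal subgroup in $\HH$ with index prime to $\ell_0$ is the stabiliser $X_\Delta$ of a subset $\Delta$.

First suppose $\ell_0$ divides the index of some $H\in\HH$, and choose this index to be minimal. We take $\ell=\ell_0$, so (II) holds. Suppose $H$ is not maximal. Its maximal overgroups have index prime to $\ell_0$, so they are subset stabilisers, and therefore $H=X\cap\prod_j{\rm Sym}(\Delta_j)$ for a partition $\{\Delta_j\}$ of $\{1,\ldots,n\}$. Each part has size less than $\ell_0$, because $\ell_0\nmid|H|$. There is a union $\Delta$ of parts with
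\[
n-\ell_0<|\Delta|<\ell_0.
\]
Indeed, either a single part will do, or a minimal union of size greater than $n-\ell_0$ has size at most $2(n-\ell_0)<\ell_0$. A maximal subgroup containing $X_\Delta$ contains $H$, so it is a subset stabiliser of index prime to $\ell_0$. It must be $X_\Delta$ itself, whose index is divisible by $\ell_0$. This contradiction proves (I).

Now suppose every member of $\HH$ has index prime to $\ell_0$. Then each $H\in\HH$ is of the form $X\cap\prod_j{\rm Sym}(\Delta_j)$, where the largest part has size $n-k(H)\geqs\ell_0$. Thus
\[
|X:H|=\frac{n(n-1)\cdots(n-k(H)+1)}{w(H)}
\]
for some divisor $w(H)$ of $k(H)!$. Let $k<n/3$ be the largest value of $k(H)$. By Lemma \ref{l:nt}(iii), there is a prime $\ell>k$ dividing one of $n,\ldots,n-k+1$, and it divides exactly one of them. So $v_\ell(|X:H|)$ takes exactly one nonzero value on $\HH$, which gives (II). If $\ell$ divides $|X:H|$, then it divides $\binom{n}{k(H)}$. This is the index of the stabiliser of the largest part, which is a maximal overgroup of $H$. Hence (I) also holds.
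\end{proof}

\section{Infinite products}\label{s:prod}

Throughout this section, $\sigma$ is a finite set of primes and all polynomials in $\PP$ are in the variables $y_p$ with $p\in\sigma$. A family of positive integers is \emph{proper} if it takes each value finitely often.

\subsection{Signs of coefficients}

The identity $\prod_{k\geqs 0}(1+y_m^{2^k})=(1-y_m)^{-1}$ shows that an infinite product of monogenic polynomials can be cancelled by a binomial. The next result shows that nothing of this kind happens for other irreducible polynomials.

\begin{prop}\label{p:sign}
Let $(f_i)_{i\in I}$ be a family taken from a finite subset of $\PP$, let $(r_i)_{i\in I}$ be a proper family and let $\ell\in\sigma$. Put $Q=\prod_if_i^{[r_i]}$. Suppose that the coefficient of $y_n$ in $\log Q$ is nonnegative whenever $\ell$ divides $n$. Then every irreducible factor of each $f_i$ that involves $\ell$ is monogenic.
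\end{prop}

\begin{proof}
Suppose otherwise. Factorise each $f_i$ and discard the irreducible factors that are monogenic or do not involve $\ell$. We may then assume that $I\neq\emptyset$ and each $f_i$ is irreducible, involves $\ell$ and is not monogenic. The hypothesis on $\log Q$ still holds for the multiples of $\ell$ that are not powers of one of finitely many integers $m_1,\ldots,m_k$.

\vs

\noindent\emph{Step 1. Reduction to two variables.}

\vs

Let $\Sigma$ be the finite set of integers $n>1$ in the supports of the $f_i$. Choose a member of $\Sigma$ that maximises $v_\ell(n)/\log n$, and write it as a power of an integer $m$ that is not a proper power. Note that $\ell$ divides $m$. Let $\Lambda\leqs\mathbb{Q}^\times$ be the group generated by $\sigma$. The homomorphism
\[
\Lambda\to\mathbb{R},\qquad n\mapsto v_\ell(m)\log n-v_\ell(n)\log m
\]
has kernel $\langle m\rangle$ and is nonnegative on $\Sigma$. By approximating it with a rational homomorphism on $\Lambda/\langle m\rangle$ and clearing denominators, we obtain a homomorphism $\phi:\Lambda\to\mathbb{Z}$ such that $\phi(m)=0$, $\phi$ is positive on $\Sigma\setminus\langle m\rangle$, and $\phi$ takes distinct values on the distinct cosets of $\langle m\rangle$ that meet $\Sigma$.

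Consider the substitution $y_n\mapsto u^{\phi(n)}z^{v_\ell(n)}$. It sends $y_n$ to a nonconstant monomial for each $n\in\Sigma$. So it defines a continuous homomorphism from the ring of series supported on the monoid generated by $\Sigma$ to $\mathbb{Q}[[u,z]]$. Write the image of $f_i$ as $\sum_{a\geqs 0}f_{i,a}(z)u^a$. Then $f_{i,a}\in\mathbb{Z}[z]$ and $f_{i,0}(0)=1$, and our choice of $m$ ensures that some $f_{i,0}$ is nonconstant.

For fixed $i$, the polynomials $f_{i,a}$ have no common complex root. Indeed, if $f_{i,a}\neq 0$, then the terms of $f_i$ with $\phi(n)=a$ sum to $y_{n_a}g_a(y_m)$ for some integer $n_a$ and $g_a\in\mathbb{Z}[x]$, and we have $f_{i,a}(z)=z^{v_\ell(n_a)}g_a(z^{v_\ell(m)})$. A common root would be nonzero, so the $g_a$ would have a nonconstant common factor $g\in\mathbb{Z}[x]$. Then $g(y_m)$ would divide $f_i$, which is irreducible and not monogenic.

For $a\geqs 1$, set $h_{i,a}(z)=f_{i,a}(z^{r_i})/f_{i,0}(z^{r_i})$ and write
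\[
\log\prod_i\Big(1+\sum_{a\geqs 1}h_{i,a}(z)u^{ar_i}\Big)=\sum_{N\geqs 1}U_N(z)u^N.
\]
Each $U_N$ is a polynomial in finitely many of the $h_{i,a}$, and it is homogeneous of weight $N$ if we give $h_{i,a}$ the weight $ar_i$. Also, $U_N$ is the coefficient of $u^N$ in the image of $\log Q$. For fixed $N\geqs 1$, at most one power of each $m_j$ has $\phi$-value $N$. Hence \emph{all but finitely many Taylor coefficients of the rational function $U_N$ are nonnegative.}

\vs

\noindent\emph{Step 2. Behaviour at a pole.}

\vs

Let $Z$ be the set of poles in $\mathbb{C}$ of all the $h_{i,a}$. By Step 1, this is the set of roots of all the $f_{i,0}(z^{r_i})$, and it is nonempty. If $f_{i,0}$ is nonconstant, then the least modulus $\rho_i$ of a root is at most $1$, because $f_{i,0}$ has integer coefficients and constant term $1$. So $\rho_i^{1/r}$ is a nondecreasing function of $r$. There are finitely many possibilities for $f_{i,0}$, and it follows that the moduli of the elements of $Z$ attain a minimum $\rho>0$.

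Fix $\zeta\in Z$ and let $d_{i,a}\geqs 0$ be the order of the pole of $h_{i,a}$ at $\zeta$. Since $\zeta\neq 0$, we have $d_{i,a}\leqs\deg f_{i,0}$, so these orders are bounded. As $(r_i)$ is proper, the maximum
\[
\kappa=\max_{i,a}\frac{d_{i,a}}{ar_i}>0
\]
exists and is attained by finitely many pairs $(i,a)$. The limit
\[
e_{i,a}=\lim_{\varepsilon\to 0^+}\varepsilon^{\kappa ar_i}h_{i,a}((1-\varepsilon)\zeta)
\]
exists, and it is nonzero precisely for these pairs. Therefore $E(u)=\prod_i(1+\sum_ae_{i,a}u^{ar_i})$ is a nonconstant polynomial. By the homogeneity of $U_N$, we have
\begin{equation}\label{e:lim}
\log E(u)=\sum_{N\geqs 1}\Big(\lim_{\varepsilon\to 0^+}\varepsilon^{\kappa N}U_N((1-\varepsilon)\zeta)\Big)u^N.
\end{equation}
In particular, some $U_N$ has a pole at $\zeta$.

Apply this with $|\zeta|=\rho$. The resulting function $U_N$ has radius of convergence exactly $\rho$. Its coefficients are eventually nonnegative, so it has a pole at $\rho$ by Pringsheim's theorem. Hence $\rho\in Z$, and we may take $\zeta=\rho$ in \eqref{e:lim}. Each $U_N$ is bounded below on $[0,\rho)$, so all the limits in \eqref{e:lim} are now nonnegative. But the exponential of a nonzero series with nonnegative coefficients and no constant term is not a polynomial. This contradiction completes the proof.
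\end{proof}

\subsection{Zeros}

For $c=(c_p)\in\mathbb{C}^\sigma$, let $f(cz)$ be the image of a series $f$ under the substitution $y_p\mapsto c_pz$. Let $\mathbb{T}$ be the unit circle. The next lemma is a variant of Kronecker's theorem in several variables (compare Boyd \cite{Boyd}).

\begin{lem}\label{l:kron}
If $f\in\PP$ is not split, then there exists $c\in\mathbb{T}^\sigma$ such that $f(cz)$ has a zero with $|z|<1$.
\end{lem}

\begin{proof}
Suppose there is no such $c$. Let $D$ be the total degree of $f$ and write $\log f=\sum_n\lambda(n)y_n$. For each $c\in\mathbb{T}^\sigma$, $f(cz)$ is a product of at most $D$ factors $1-\beta z$ with $|\beta|\leqs 1$. So the coefficient of $z^k$ in $\log f(cz)$ has modulus at most $D/k$. Taking Fourier coefficients on $\mathbb{T}^\sigma$ gives $\Omega(n)|\lambda(n)|\leqs D$.

There are unique integers $e(n)$ such that $f=\prod_{n>1}(1-y_n)^{e(n)}$, and taking logarithms yields
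\[
-\Omega(n)\lambda(n)=\sum_{m^d=n}\Omega(m)e(m).
\]
Here $d$ divides $\Omega(n)$, so M\"obius inversion gives $\Omega(n)|e(n)|\leqs 2D\sqrt{\Omega(n)}$. Hence $e(n)=0$ if $\Omega(n)>4D^2$. So $f$ divides a finite product of polynomials $1-y_n$, and thus $f$ is split.
\end{proof}

\subsection{Power sums}

The following argument is adapted from Detomi and Lucchini \cite{DL06}. Our hypothesis on the exponents lets us avoid the Skolem--Mahler--Lech theorem.

\begin{lem}\label{l:power}
Let $b\geqs 2$ and $t\geqs 1$ be integers with $(t,b!)=1$. Let $(r_j)_{j\in J}$ be a proper family with no prime divisors greater than $b$, and let $\beta_j\in\mathbb{C}^\times$. Suppose $\prod_j(1-\beta_jz^{r_j})$ is a rational function. For $\theta>0$, put $J_\theta=\{j : |\beta_j|=\theta^{r_j}\}$, and call $\theta$ \emph{regular} if $\beta_j^t$ is a positive real number for all but finitely many $j\in J_\theta$. Then the union of the sets $J_\theta$ with $\theta$ regular is finite.
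\end{lem}

\begin{proof}
Write the rational function as $\prod_{k=1}^D(1-\gamma_kz)^{\epsilon_k}$, with $\gamma_k\in\mathbb{C}^\times$ and $\epsilon_k=\pm 1$. Taking logarithms gives
\[
\sum_{k}\epsilon_k\gamma_k^n=\sum_{r_j\mid n}r_j\beta_j^{n/r_j}\qquad(n\geqs 1).
\]
Fix $M\geqs 1$ and put $n=M(1+b!\,x)$ for $x=0,1,2,\ldots$. Then $r_j$ divides $n$ if and only if it divides $M$, so both sides are finite linear combinations of geometric sequences in $x$. Geometric sequences with distinct nonzero ratios are linearly independent, so the equation still holds if we keep only the terms whose ratio has modulus $\theta^{b!M}$. Setting $x=0$ and $\omega_j=\beta_j/|\beta_j|$, we get
\begin{equation}\label{e:sum}
\Big|\sum_{j\in J_\theta,\ r_j\mid M}r_j\omega_j^{M/r_j}\Big|\leqs D_\theta,
\end{equation}
where $D_\theta$ is the number of $k$ with $|\gamma_k|=\theta$.

Let $\theta$ be regular and let $J'$ be any finite subset of $J_\theta$ containing all $j\in J_\theta$ with $\omega_j^t\neq 1$. By Dirichlet's approximation theorem, there is a positive multiple $M$ of $t\prod_{j\in J'}r_j$ such that $\omega_j^{M/r_j}$ has real part at least $1/2$ for all $j\in J'$. For each of the other terms in \eqref{e:sum}, $t$ divides $M/r_j$ and so $\omega_j^{M/r_j}=1$. Thus $|J'|\leqs 2D_\theta$, and the union in the statement has at most $2D$ elements.
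\end{proof}

\begin{cor}\label{c:binom}
Let $b\geqs 2$ and suppose $\prod_{j\in J}(1-\alpha_jy_{n_j}^{r_j})$ is a convergent product of binomials, where $n_j\leqs b$ and $r_j$ has no prime divisor greater than $b$. If the product is rational, then $J$ is finite.
\end{cor}

\begin{proof}
Write the product as $A/B$ and choose positive real numbers $c_p$ such that $B(cz)\neq 0$. The substitution $y_p\mapsto c_pz$ gives a rational function $\prod_j(1-\beta_jz^{\Omega(n_j)r_j})$ with all $\beta_j>0$. The exponents form a proper family with no prime divisors greater than $b$, so Lemma \ref{l:power} applies with $t=1$, and every $\theta$ is regular.
\end{proof}

\section{Proof of Theorem \ref{t:primes}}\label{s:primes}

We use the notation of Theorem \ref{t:red}. Let $\pi$ be the set of primes involved in $P_G^{\odd}$. Clearly $\pi\subseteq\pi(G)$, so we assume that $\pi$ is finite and prove that $\pi(G)$ is finite.

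\begin{lem}\label{l:step1}
If $T_i$ is nonabelian and $|T_i|>c(\pi)$, then $F_i$ is a product of binomials.
\end{lem}

\begin{proof}
Let $\sigma$ be the set of odd prime divisors of $|T_i|$. Let $I$ be the set of $j$ such that $T_j$ is nonabelian, $|T_j|\leqs\max\{c(\sigma),|T_i|\}$ and $F_j^\sigma\neq 1$. Then $i\in I$ and $F_i^\sigma=F_i$. The polynomials $F_j^\sigma$ with $j\in I$ lie in a finite subset of $\PP$, and $(r_j)_{j\in I}$ is proper because $\prod_jQ_j$ converges.

If $j\notin I$, then $Q_j^\sigma$ is $1$ or a binomial, by Theorem \ref{t:red} and Proposition \ref{p:finite}. So $\log Q_j^\sigma$ has no positive coefficient. Now
\[
\log\prod_{j\in I}(F_j^\sigma)^{[r_j]}=\log P_G^\sigma-\sum_{j\notin I}\log Q_j^\sigma,
\]
and $\log P_G^\sigma$ only involves primes in $\pi$. Hence Proposition \ref{p:sign} applies for every $\ell\in\sigma\setminus\pi$. It shows that each irreducible factor $g$ of $F_i$ involving a prime outside $\pi$ is monogenic, and then $g^\pi=1$. The product of the remaining irreducible factors is therefore $F_i^\pi$, which is $1$ or $1-y_n$ by Proposition \ref{p:finite}. So $F_i$ is split, and we conclude via Proposition \ref{p:split}.
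\end{proof}

Let $\tau$ be the union of $\pi$ and the set of odd primes that are at most $c(\pi)$.

\begin{lem}\label{l:step2}
We have $Q_i=Q_i^\tau$ for all $i$.
\end{lem}

\begin{proof}
By Theorem \ref{t:red} and Lemma \ref{l:step1}, either $Q_i=Q_i^\tau$ or $Q_i$ is a product of binomials. In both cases, $Q_i/Q_i^\tau$ is a possibly empty product of binomials, so its logarithm has no positive coefficient. These logarithms sum to $\log(P_G^{\odd}/P_G^\tau)=0$, so they all vanish.
\end{proof}

\begin{lem}\label{l:step3}
The orders of the nonabelian groups $T_i$ are bounded.
\end{lem}

\begin{proof}
Suppose $|T_i|>c(\tau)$. We have $F_i^\tau=F_i\neq 1$, so Proposition \ref{p:finite} implies that $T_i=A_n$ and $F_i=1-y_n$, where $n$ is a $\tau$-number. In particular, $n$ is odd and $X_i$ is $A_n$ or $S_n$.

We claim that every maximal subgroup of $X_i$ of odd index is a point stabiliser. Note that all subgroups of odd index are supplements. If the claim is false, let $m$ be the least index of a counterexample, so $m\neq n$. A non-maximal subgroup of index $m$ with nonzero M\"obius number would be an intersection of at least two point stabilisers, and its index would be divisible by the even number $n(n-1)$. So there is no such subgroup, and $m$ lies in the support of $F_i$ by Lemma \ref{l:least}. This contradiction proves the claim.

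It follows that a Sylow $2$-subgroup of $X_i$ has a unique maximal overgroup, and that $n=2^k+1$ for some $k$ (see \cite[Corollary 2.4 and Theorem 1]{BBGT}). Hence $n(n-1)$ is a $(\tau\cup\{2\})$-number, and $n$ is bounded by Lemma \ref{l:nt}(ii).
\end{proof}

Finally, let $p\in\pi(G)$ be odd and choose $i$ minimal such that $p$ divides $|N_i|$. If $N_i$ is nonabelian, then $p$ is bounded by Lemma \ref{l:step3}. Otherwise, $N_i$ has a complement in $L_i$ by the Schur--Zassenhaus theorem, so $Q_i$ involves $p$ and $p\in\tau$ by Lemma \ref{l:step2}. Therefore $\pi(G)$ is finite, and the proof of Theorem \ref{t:primes} is complete.

\section{Proofs of Theorems \ref{t:main} and \ref{t:odd}}\label{s:main}

We first use Clifford theory to control the exponents $r_i$, in the spirit of \cite{DL06,DuL2}.

\begin{lem}\label{l:smooth}
If $\pi(G)$ is finite, then there is an integer $b$ such that, for all $i$, $|T_i|\leqs b$ and $r_i$ has no prime divisor greater than $b$.
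\end{lem}

\begin{proof}
Applying Proposition \ref{p:finite} to a Sylow $2$-subgroup shows that there are finitely many simple $\pi(G)$-groups. Let $b$ be the largest of their orders, including the abelian ones. If $T_i$ is nonabelian, then $r_i$ divides $|L_i|$ and the result follows. So assume $T_i=C_p$.

We claim that the degree of an irreducible projective representation of a finite $\pi(G)$-group $L$ over $\overline{\mathbb{F}}_p$ has no prime divisor greater than $b$. If $L$ is trivial or simple, the degree is at most $|L|\leqs b$. Otherwise, take a proper nontrivial normal subgroup $N$. By Clifford theory, the degree is $|L:K|d_1d_2$, where $N\leqs K\leqs L$ and $d_1,d_2$ are the degrees of irreducible projective representations of $N$ and $K/N$. The claim follows by induction on $|L|$.

Now $N_i$ is an irreducible $\mathbb{F}_pL_i$-module. If its endomorphism field is $\mathbb{F}_{p^e}$, then $r_i=ed$, where $d$ is the degree of an absolutely irreducible representation. The traces of this representation generate $\mathbb{F}_{p^e}$ and are sums of $|L_i|$-th roots of unity. So $e$ divides the Euler totient of $|L_i|$, whose prime divisors are at most $b$.
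\end{proof}

\begin{proof}[Proof of Theorem \ref{t:odd}]
The maximal subgroups of odd index are the conjugates of the members of $\mathcal{M}(R)$, so (ii) and (iii) are equivalent. If (ii) holds, then $P_G^{\odd}$ is a finite series by \eqref{e:hall}.

Now assume (i). By Lemma \ref{l:rat} and Theorem \ref{t:primes}, $\pi(G)$ is finite, so we can take $b$ as in Lemma \ref{l:smooth}. There are finitely many possibilities for $F_i$. Since $\prod_iQ_i$ converges, the $r_i$ with $Q_i\neq 1$ form a proper family. Write $P_G^{\odd}=A/B$, let $\sigma$ be a finite set containing $\pi(G)$ and the primes involved in $A$ and $B$, and let $B_0$ be a nonzero homogeneous component of $B$.

We claim that all but finitely many of the $F_i$ are split. If not, then there is a nonsplit $f\in\PP$ with $F_i=f$ for infinitely many $i$. The set of $c\in\mathbb{T}^\sigma$ such that $f(cz)$ has a zero with $|z|<1$ is open, and it is nonempty by Lemma \ref{l:kron}. The condition $B_0(c)\neq 0$ defines a dense open subset of $\mathbb{T}^\sigma$. So for a sufficiently large prime $t>b$, both conditions hold at a point $c$ whose coordinates are $t$-th roots of unity. Choose an integer $a$ such that $F_i=f$ and $ar_i\equiv 1\pmod t$ for infinitely many $i$, and put $d=c^a$ (coordinatewise). Then $B_0(d)$ is a Galois conjugate of $B_0(c)$, so it is nonzero. Hence the substitution $y_p\mapsto d_pz$ sends $P_G^{\odd}$ to a rational function.

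Under this substitution, each $Q_i$ becomes a finite product of terms $1-\beta z^{r_i}$ with $\beta\neq 0$. If $T_i$ is abelian, then $\beta^t>0$ by Theorem \ref{t:red}(i). If $T_i$ is nonabelian, then $Q_i$ becomes $F_i(d^{r_i}z^{r_i})$, so $\beta$ lies in a finite set that does not depend on $i$. Given $\beta$ and $\theta\neq 1$, the equation $|\beta|=\theta^r$ has at most one solution $r$. So every $\theta\neq 1$ is regular in the sense of Lemma \ref{l:power}, and only finitely many terms have $|\beta|\neq 1$. However, infinitely many $Q_i$ become $f(cz^{r_i})$, and each of these contributes a term with $|\beta|>1$. This contradiction proves the claim.

By Proposition \ref{p:split} and Theorem \ref{t:red}, all but finitely many $Q_i$ are now products of binomials $1-\alpha y_n^{r_i}$ with $n\leqs b$. Removing the other factors preserves rationality, so Corollary \ref{c:binom} shows that there exists $k$ with $Q_i=1$ for all $i\geqs k$. Then (ii) follows from Theorem \ref{t:red}(iii). In addition, $G_k$ is prosoluble by Theorem \ref{t:red}(ii).
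\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $G/\Phi(G)$ is finite, then $P_G=P_{G/\Phi(G)}$ is a finite series. Conversely, suppose $P_G$ is rational. Then $P_G^{\odd}$ is rational by Lemma \ref{l:rat}, and we take $b$ and $k$ as in the previous proof. If $i\geqs k$, then $Q_i=1$, so $T_i$ is abelian and $P_i$ is either $1$ or a binomial $1-\alpha_iy_2^{r_i}$. The product $\prod_{i\geqs k}P_i$ is rational, so Corollary \ref{c:binom} implies that $P_i=1$ for all large $i$. By Theorem \ref{t:red}(iii), $\Phi(G)$ contains one of the open subgroups $G_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
A finite series is rational, so (i) follows from Theorem \ref{t:odd}. For (ii), there is an index-preserving lattice isomorphism between the finite index subgroups of $\Gamma$ and the open subgroups of its profinite completion, and we apply Theorem \ref{t:main}.
\end{proof}

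\end{document}
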